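\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,enumitem,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{alphtheorem}{Theorem}
\newtheorem{alphcorollary}[alphtheorem]{Corollary}
\renewcommand{\thealphtheorem}{\Alph{alphtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\mult}{mult}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
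\newcommand{\VV}{\mathbb{V}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ratmap}{\dashrightarrow}

\title[Maehara--Severi for non-uniruled bases]{The theorem of Maehara--Severi for fibrations with non-uniruled base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complex variety admits proper morphisms with connected fibers onto only finitely many smooth non-uniruled varieties, up to birational equivalence. The same holds for orbifold bases with pseudo-effective canonical class. There may be infinitely many such morphisms, but all of them arise from finitely many relative Albanese varieties by dividing out abelian subvarieties. We also show that a projective variety has only finitely many fibrations onto simply connected Calabi--Yau or hyperk\"ahler manifolds. The main step is a second variation argument which turns an infinite set of fibrations into Killing fields of a Ricci-flat metric.
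\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

By the classical theorems of De Franchis and Severi, the function field of a variety contains only finitely many function fields of curves of genus at least two. Maehara \cite{Maehara} extended this to subfields of general type of any transcendence degree, given the boundedness of pluricanonical maps established later in \cite{HM,Takayama,Tsuji}. Bartsch, Javanpeykar and Rousseau \cite{BJR} recently showed that it is enough for the \emph{orbifold} base of the map to be of general type. In this paper we ask what remains true when the canonical class of the base is only pseudo-effective, and we answer this question for proper morphisms with connected fibers.
\smallbreak

Non-uniruled targets were already proposed by Ueno, in a version with a fixed polarization (see \cite{Dethloff}). Without a polarization, the model result is the following theorem \cite{LOZ}.

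\begin{theorem*}[Lenstra--Oort--Zarhin]
An abelian variety has only finitely many abelian subvarieties up to automorphisms.
\end{theorem*}

Thus an abelian variety can have infinitely many fibrations, while their bases are finite in number. Connectedness of the fibers is essential here, as isogenies show. To state our generalization, recall that a \emph{smooth C-pair} consists of a smooth variety $\overline Y$ and a $\QQ$-divisor $\Delta=\sum(1-\frac1{m_i})D_i$ with snc support and $m_i\in\ZZ_{\geq1}\cup\{\infty\}$. A dominant morphism $f\colon X\to\overline Y$ is a \emph{morphism to the C-pair} if every component of $f^*D_i$ has multiplicity at least $m_i$.

\begin{definition}\label{def:psef}
Let $X$ be a smooth variety. A \emph{fibration} on $X$ is a proper surjective morphism $f\colon X\to Y$ with connected fibers onto a normal quasi-projective variety. Two fibrations are \emph{equivalent} if they define the same subfield of $\CC(X)$. We call $f$ \emph{pseudo-effective} if $Y$ is an open subset of a projective variety $\overline Y$ carrying a $\QQ$-divisor $\Delta$ such that $K_{\overline Y}+\Delta$ is pseudo-effective and one of the following holds.
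\begin{enumerate}
\item The variety $\overline Y$ has terminal singularities and $\Delta=0$.
\item The pair $(\overline Y,\Delta)$ is a smooth C-pair and $f$ is a morphism to it.
\end{enumerate}
\end{definition}

A fibration onto a smooth non-uniruled variety is pseudo-effective by \cite{BDPP}. So is a fibration onto a minimal model, or onto a smooth variety of non-negative logarithmic Kodaira dimension. Nothing is assumed about flatness or about the singular fibers.

\begin{alphtheorem}\label{thm:finite}
Let $X$ be a smooth complex variety. Then the bases of the pseudo-effective fibrations on $X$ fall into finitely many birational equivalence classes.
\end{alphtheorem}

The proofs in \cite{Maehara,BJR} begin by bounding the graphs of the maps. This is impossible here, since the fibers can have unbounded degree. We instead deduce Theorem~\ref{thm:finite} from a description of the fibrations themselves.

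\begin{definition}\label{def:family}
Put $K=\CC(X)$. Let $\CC(B)\subseteq K$ be a subfield which is algebraically closed in $K$, and let $K_1/K$ be a finite Galois extension with group $G$. Let $F_1$ be the algebraic closure of $\CC(B)$ in $K_1$, and let $Z$ be the Albanese torsor of a smooth projective model of $K_1/F_1$. It is a torsor under an abelian variety $A$ over $F_1$, and $G$ acts semilinearly on $Z$ and $A$. The \emph{abelian family} defined by these data is the set of fibrations $X\to Y$ with
\[ \CC(Y)=F_1(Z/A')^G \]
for some $G$-stable abelian subvariety $A'\subseteq A$ such that $\Spec K_1\to Z/A'$ is dominant.
\end{definition}

\begin{alphtheorem}\label{thm:structure}
Let $X$ be a smooth complex variety. Then the pseudo-effective fibrations on $X$ lie in finitely many abelian families.
\end{alphtheorem}

As in the Mordell--Lang theorem, abelian subvarieties thus account for every failure of finiteness. If $A'\neq A$, the base $Y$ is covered by rational images of abelian varieties. We therefore obtain actual finiteness as soon as this is excluded.

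\begin{alphcorollary}
A smooth complex variety has, up to equivalence, only finitely many pseudo-effective fibrations whose base is not covered by images of nonconstant rational maps from abelian varieties.
\end{alphcorollary}

Here are two examples. If $E$ is an elliptic curve and $X\subseteq E^m$ is a smooth ample divisor with $m\geq3$, then $X$ is of general type and has infinitely many fibrations onto $E$. Next, let $S^\circ$ be the union of the smooth fibers of an elliptic K3 surface $S\to\mathbb P^1$ with a section. The maps $(x,y)\mapsto ax+by$ with $a,b$ coprime give infinitely many pseudo-effective fibrations
\begin{equation}\label{eq:K3}
S^\circ\times_{\mathbb P^1}S^\circ\longrightarrow S^\circ .
\end{equation}
Here $B=\mathbb P^1$, although the bases have Kodaira dimension zero. When the source is projective, K3 surfaces and their higher-dimensional analogues behave like varieties of general type.

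\begin{alphtheorem}\label{thm:CY}
Let $X$ be a smooth complex projective variety. Up to equivalence, there are only finitely many fibrations $X\to Y$ such that $Y$ has canonical singularities, $K_Y\sim0$, and every quasi-\'etale cover of $Y$ has irregularity zero. In particular, this applies to simply connected Calabi--Yau and hyperk\"ahler manifolds $Y$.
\end{alphtheorem}

The target is not fixed in Theorem~\ref{thm:CY}. Our proofs use no boundedness or Torelli theorem for Calabi--Yau varieties, and they use abundance only in numerical dimension zero.
\smallbreak

Two earlier results point in the same direction. Hwang, Kebekus and Peternell \cite{HKP} showed that \emph{continuous} families of surjections onto a fixed non-uniruled variety come from abelian varieties of automorphisms of a cover. Lins Neto \cite{LinsNeto} found pencils of plane foliations with infinitely many algebraically integrable members, and these are quotients of linear foliations on abelian surfaces (see \cite{Guillot}). Theorem~\ref{thm:structure} concerns discrete sets of fibrations, as in the second result.
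\smallbreak

The proof runs as follows. Passing to the generic fiber of a common quotient reduces us to fibrations $f$ whose bases are birational to Calabi--Yau varieties of some dimension $p$. Each such $f$ provides a holomorphic $p$-form $\omega$ and a nef class $h$ on the source, with $h\omega=0$ and $h^{p+1}=0$. These equations persist on the real Zariski closure of the pairs $(\omega,h)$, so we can differentiate them twice. Together with the Monge--Amp\`ere equation on the base, they force equality in a Cauchy--Schwarz inequality. Equality says that the periods of the derivative of $\omega$ are Killing fields (Proposition~\ref{prop:killing}). The abelian varieties are built from these fields.
\smallbreak

Our theorems concern morphisms, whereas \cite{Maehara,BJR} allow rational maps. We do not prove Theorems~\ref{thm:finite} and~\ref{thm:structure} for rational maps; see Section~\ref{sec:rational}.

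\subsection{Conventions}
Varieties are integral and, except in Section~\ref{sec:proofs}, defined over $\CC$. An open subset is \emph{big} if its complement has codimension at least two. A finite surjection of normal varieties is \emph{quasi-\'etale} if it is \'etale over a big open subset. \emph{Standard coefficients} are those of the form $1-\frac1m$. We write $dd^c=i\partial\bar\partial$.

\section{Preliminaries}

\subsection{The conormal sheaf}
For a fibration $f\colon V\to Y$ with $\dim Y=p$, we let $Y^\circ\subseteq Y_{\mathrm{reg}}$ be the open set over which $f$ is smooth. We let $N_f\subseteq\Omega^1_V$ and $L_f\subseteq\Omega^p_V$ be the saturated subsheaves which agree with $f^*\Omega^1_Y$ and $f^*\Omega^p_Y$ over $Y^\circ$. A rational function $\varphi$ on $V$ lies in $\CC(Y)$ if and only if $d\varphi$ is a rational section of $N_f$.

\subsection{Almost all fibrations}
We will pass to infinite subsets many times, and an ultrafilter keeps track of this. A \emph{system} of fibrations on $V$ is a collection $(f_s\colon V\to Y_s)_{s\in S}$ together with an ultrafilter on $S$. A property holds for \emph{almost all} $s$ if it holds on a member of the ultrafilter. We write $k_s=\CC(Y_s)$, $N_s=N_{f_s}$ and $L_s=L_{f_s}$.

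A function of $s$ with finitely many values is constant for almost all $s$. In particular we may assume that $p=\dim Y_s$ and $q=\dim V-p$ are constant. Given points $x_s$ of a scheme of finite type, there is a smallest closed subset containing almost all $x_s$, which we call their \emph{generic closure}. It is irreducible, and each of its nonempty open subsets contains almost all $x_s$.

\begin{definition}
A system on a smooth projective variety $V$ with $p,q\geq1$ is \emph{connecting} if every rational function which lies in $k_s$ for almost all $s$ is constant.
\end{definition}

If an element of $\overline{\CC(V)}$ is algebraic over $k_s$, then the coefficients of its minimal polynomial over $\CC(V)$ lie in $k_s$. Hence, if the system is connecting and $V'\to V$ is a generically finite surjection of smooth projective varieties, the Stein factorizations of the maps $V'\to Y_s$ form a connecting system.

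\subsection{Ricci-flat metrics and minimal models}

\begin{theorem}[{\cite[Theorems A and B]{EGZ}}]\label{thm:EGZ}
Let $Y$ be a normal projective variety of dimension $p$ with an ample divisor $\Lambda$, and let $\widetilde Y\to Y$ be a resolution. Let $\omega\neq0$ be a holomorphic $p$-form on $\widetilde Y$, scaled so that $p!\int i^{p^2}\omega\wedge\bar\omega=\Lambda^p$. Then the pullback of the class of $\Lambda$ contains a unique closed positive current $g$ with bounded potentials such that
\[ g^p=p!\,i^{p^2}\omega\wedge\bar\omega. \]
It is a K\"ahler form on the part of $Y_{\mathrm{reg}}$ where $\omega$ does not vanish.
\end{theorem}

On this open set $g$ is Ricci-flat, and hence real-analytic.

\begin{theorem}[{\cite{Druel}, \cite{Gongyo}, \cite[V.4.9]{Nakayama}}]\label{thm:MMP}
Let $(Y,\Delta)$ be a $\QQ$-factorial projective klt pair with $\Delta$ rational and $K_Y+\Delta$ pseudo-effective. Suppose that, for every Cartier divisor $D$, the numbers $h^0(m(K_Y+\Delta)+D)$ are bounded for divisible $m$. Then there is a birational contraction $\phi\colon Y\ratmap Y^{\min}$ onto a $\QQ$-factorial projective variety such that $(Y^{\min},\phi_*\Delta)$ is klt and $K_{Y^{\min}}+\phi_*\Delta\sim_\QQ0$.
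\end{theorem}

\section{Chains of fibers}

Let $(f_s)_{s\in S}$ be fibrations on a smooth quasi-projective variety $X$. For a closed subvariety $R$ meeting $f_s^{-1}(Y_s^\circ)$, let $R^s$ be the closure of $f_s^{-1}(f_s(R)\cap Y_s^\circ)$. It is irreducible, it contains $R$, and it is complete if $R$ is. For a word $w=s_1\cdots s_k$ in $S$ and a general point $x$, let $R_w(x)$ be the result of applying these operations successively to $\{x\}$. The following is a generic form of Campana's quotient \cite{Campana81}.

\begin{lemma}\label{lem:quotient}
There are a word $w$ and a dominant rational map $\rho\colon X\ratmap B$ with $\CC(B)=\bigcap_{s\in S}k_s$ such that, for general $x$, the closure of the fiber of $\rho$ through $x$ is the complete variety $R_w(x)$.
\end{lemma}
\begin{proof}
The $R_w(x)$ are the general fibers of a subvariety $\mathcal R_w\subseteq X\times X$, obtained from the diagonal by the same operations for the maps $\mathrm{id}\times f_s$. Choose $w$ with $\dim\mathcal R_w$ maximal. Then $\mathcal R_{ww'}=\mathcal R_w$ for every word $w'$. For general $(x,y)\in\mathcal R_w$ we get $R_w(y)\subseteq R_{ww}(x)=R_w(x)$. Equality holds for reasons of dimension, since $y$ is also a general point of $X$. Hence the rational map $\rho\colon x\mapsto[R_w(x)]$ onto its image $B$ in the Chow variety has the $R_w(x)$ as general fibers.

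The fiber of $f_s$ through a general $x$ lies in $R_{ws}(x)=R_w(x)$, so $\CC(B)\subseteq k_s$. Conversely, a function lying in every $k_s$ is constant on $R_w(x)$.
\end{proof}

Now consider a connecting system on $V$. Fix a very ample divisor $H$ and let $\alpha_s=F_s\cdot H^{q-1}$, where $F_s$ is a general fiber of $f_s$. We call a $\QQ$-divisor $M$ \emph{negligible} if $M\cdot\alpha_s=0$ for almost all $s$. The first part of the next lemma is close to results in \cite{BDPP,Lehmann}. We prove it by bounding multiplicities along chains, as in the proof of boundedness of Fano manifolds \cite{KMM}.

\begin{lemma}\label{lem:negligible}
For a connecting system on $V$, the following hold.
\begin{enumerate}
\item If $M$ is a negligible divisor and $D$ is any divisor, then $h^0(mM+D)$ is bounded in $m$.
\item Two effective negligible $\QQ$-divisors which are numerically equivalent are equal.
\item A holomorphic $1$-form which is a section of $N_s$ for almost all $s$ is zero.
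\item If $L_s$ is pseudo-effective for almost all $s$, then almost all $L_s$ have the same numerical class, and this class is negligible.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:quotient}, each member of the ultrafilter contains the letters of a word $w=s_1\cdots s_k$ with $R_w(x)=V$.

(i) We claim that every effective divisor $E$ satisfies
\[ \mult_RE\leq\mult_{R^s}E+E\cdot\alpha_s . \]
Let $x\in R$ be general and let $F$ be the fiber of $f_s$ through $x$. Then $E$ has multiplicity $e=\mult_{R^s}E$ along $F$. The normal bundle of $F$ is trivial, so the terms of order $e$ in the expansion of the equation of $E$ along $F$ are sections of $\cO_F(E)$, not all zero. A nonzero such section has multiplicity at most $E\cdot\alpha_s$ at $x$. This proves the claim.

Choose $w$ with $M\cdot\alpha_{s_j}=0$ for all $j$, and fix a general $x$. By the claim, every member of $|mM+D|$ has multiplicity at most $\sum_jD\cdot\alpha_{s_j}$ at $x$. This bounds $h^0(mM+D)$.

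(ii) We may assume that the two divisors $M,M'$ are integral. Suppose that a prime divisor $E$ has different coefficients in them. Choose $D$ such that all its numerically trivial twists are globally generated. For $0\leq j\leq m$, choose $D_j\in|D+(m-j)(M-M')|$ not containing $E$. The divisors $jM+(m-j)M'+D_j\in|mM+D|$ have distinct orders along $E$. Thus $h^0(mM+D)>m$, contradicting (i).

(iii) A global section $\eta$ of $N_s$ is, over $Y_s^\circ$, the pullback of a form on $Y_s^\circ$. If $\eta$ pulls back to zero on the smooth locus of $R$, it therefore does so on that of $R^s$. Apply this along a suitable word.

(iv) The degrees of the line subsheaves of $\Omega^p_V$ are bounded above. There are only finitely many integral pseudo-effective classes of bounded degree, so almost all $L_s$ have the same class. It is negligible because $L_s\cdot\alpha_s=0$.
\end{proof}

\section{The second variation of a fibration}

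\begin{definition}
A fibration $f\colon V\to Y$ on a smooth projective variety is \emph{of Calabi--Yau type} if some open subset $Y^\bullet\subseteq Y_{\mathrm{reg}}$ is also a big open subset of a projective variety $Y^c$ with canonical singularities and $K_{Y^c}\sim0$.
\end{definition}

Let $f$ be of Calabi--Yau type with $p,q\geq1$. A generator $\omega$ of $K_{Y^c}$ is holomorphic on every smooth model of $Y$ and has no zeros on $Y^\bullet$. We also write $\omega$ for its pullback to $V$. Fix an ample divisor $\Lambda$ on $Y$, put $h=[f^*\Lambda]$, and let $g$ be the current of Theorem~\ref{thm:EGZ}. We shrink $Y^\circ$ so that it lies in $Y^\bullet$.

Consider the following conditions on a pair $(\omega,h)\in\HH^0(V,\Omega^p_V)\times\HH^{1,1}(V,\RR)$:
\begin{equation}\label{eq:relations}
\omega\text{ is pointwise decomposable},\qquad h\cdot\omega=0\quad\text{and}\quad h^{p+1}=0\quad\text{in }\HH^*(V,\CC).
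\end{equation}
They are real algebraic conditions. Our pair satisfies them because, on a modification of $V$, it is pulled back from a smooth variety of dimension $p$. A \emph{variation} of $f$ is a smooth arc $(\omega(t),h(t))$, with $t$ real, which satisfies \eqref{eq:relations} and passes through $(\omega,h)$ at $t=0$. We do not assume that $\omega(t)$ comes from a fibration for $t\neq0$. Primes will denote derivatives at $t=0$.

Let $z_1,\dots,z_p$ be local coordinates on $Y^\circ$ with $\omega=dz_1\wedge\dots\wedge dz_p$. By decomposability,
\begin{equation}\label{eq:omega'}
\omega'\equiv\sum_j dz_1\wedge\dots\wedge dz_{j-1}\wedge\xi_j\wedge dz_{j+1}\wedge\dots\wedge dz_p\pmod\omega
\end{equation}
for unique relative holomorphic $1$-forms $\xi_j$. The map $\xi\colon N_f\to\Omega^1_V/N_f$ given by $dz_j\mapsto\xi_j$ is the derivative of the subbundle of $\Omega^1_V$ defined by $\omega(t)$. For a locally constant class $\gamma\in\HH_1(f^{-1}(y),\RR)$ we obtain a local holomorphic vector field on $Y^\circ$,
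\[ v_\gamma=\sum_j\Big(\int_\gamma\xi_j\Big)\frac{\partial}{\partial z_j}. \]

\begin{proposition}\label{prop:killing}
For every variation of $f$ and every $\gamma$, the real vector field $v_\gamma+\bar v_\gamma$ is a Killing field of $g$.
\end{proposition}
\begin{proof}
It suffices to prove this over a dense open subset. We replace $V$ by a general complete intersection of dimension $p+1$. By the Lefschetz theorem, the new general fibers are connected curves whose first homology surjects onto that of the old ones. We then replace $Y$ and $V$ by smooth models, so that $\Lambda$ becomes semiample and big. The conditions \eqref{eq:relations} are preserved by pullback. Put $c=i^{p^2}$, and multiply the arc $\omega(t)$ by a constant so that
\[ d\mu:=c\,\omega\wedge\bar\omega=g^p/p!. \]
Then $h^p=p!\,c\,\omega\bar\omega$ in cohomology. Put $V^\circ=f^{-1}(Y^\circ)$.
\smallbreak

\emph{Step 1: three intersection numbers.} Let $I=c\,h\,\omega'\bar\omega'$, a real number. Differentiating $h(t)\omega(t)=0$ gives
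\[ h'\omega+h\omega'=0,\qquad h''\omega+2h'\omega'+h\omega''=0. \]
Since $h'$ is real, the conjugate of the first equation yields
\begin{equation}\label{eq:I2}
-c\,h'\omega'\bar\omega=I.
\end{equation}
Multiplying the second by $c\,\bar\omega$ and using $h\bar\omega=0$, we get $c\,h''\omega\bar\omega=2I$. Differentiating $h(t)^{p+1}=0$ gives $h^ph'=0$ and $h^ph''+p\,h^{p-1}h'^2=0$. Hence
\begin{equation}\label{eq:I1}
-h^{p-1}h'^2=2(p-1)!\,I.
\end{equation}

\emph{Step 2: three fiber integrals.} Let $\chi$ be a smooth closed real $(1,1)$-form in the class $h'$. It has degree zero on the fibers, as $h^ph'=0$. Solving the Poisson equation on each fiber, we find a smooth real function $\psi$ on $V^\circ$ such that $\widetilde\chi=\chi+dd^c\psi$ restricts to zero on every fiber. In local coordinates on $Y^\circ$ we can thus write
\[ \widetilde\chi=i\sum_j\big(b_j\wedge d\bar z_j+dz_j\wedge\bar b_j\big)+\sum_{j,l}a_{jl}\,dz_j\wedge d\bar z_l , \]
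where the $b_j$ are well defined as smooth relative $(1,0)$-forms.

Write $(a,b)=\int i\,a\wedge\bar b$ for the inner product of $(1,0)$-forms on a fiber. At a given point of $Y^\circ$, choose the coordinates so that in addition $g=i\sum dz_j\wedge d\bar z_j$ at that point. This is possible because of the Monge--Amp\`ere equation. Put $(\xi,b)=\sum_j(\xi_j,b_j)$, and define $|\xi|^2$ and $|b|^2$ likewise. Let $f_*$ denote integration over the fibers. We have
\[ \beta:=-f_*(\widetilde\chi^2)=2\sum_{j,l}(b_j,b_l)\,i\,dz_l\wedge d\bar z_j\geq0. \]
Together with \eqref{eq:omega'}, this gives the pointwise identities
\begin{gather*}
f_*(c\,f^*g\wedge\omega'\wedge\bar\omega')=|\xi|^2d\mu,\qquad
-f_*(c\,\widetilde\chi\wedge\omega'\wedge\bar\omega)=(\xi,b)\,d\mu,\\
\beta\wedge g^{p-1}=2(p-1)!\,|b|^2d\mu .
\end{gather*}

\emph{Step 3: integration.} The current $f^*g$ is closed and positive, and lies in the class $h$. So $c\,f^*g\wedge\omega'\wedge\bar\omega'$ is a positive measure on $V$ of mass $I$, and
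\begin{equation}\label{eq:xi}
\int_{Y^\circ}|\xi|^2d\mu\leq I.
\end{equation}
The form $\psi\,\omega'\wedge\bar\omega$ contains no antiholomorphic differential along the fibers, so its fiber integral vanishes. As $\omega'$ and $\bar\omega$ are closed, it follows that $f_*(dd^c\psi\wedge\omega'\wedge\bar\omega)=0$ on $Y^\circ$. We may therefore replace $\widetilde\chi$ by the global form $\chi$ in the second identity, and \eqref{eq:I2} gives
\begin{equation}\label{eq:xib}
\int_{Y^\circ}(\xi,b)\,d\mu=I.
\end{equation}

For the third identity, note that $\beta=-f_*(\chi^2)-dd^cu$ on $Y^\circ$, where
\[ u=f_*\big(\psi(\chi+\widetilde\chi)\big)=f_*(i\,\partial\psi\wedge\bar\partial\psi)\geq0. \]
Let $\Theta$ be the direct image of a large multiple of the square of a K\"ahler form on $V$. It is a closed positive current on $Y$ with $\Theta+f_*(\chi^2)\geq0$. If $\varphi$ is a local potential of $\Theta$, then $\varphi-u$ is plurisubharmonic on $Y^\circ$. It is locally bounded above on $Y$, so it extends to a plurisubharmonic function. Consider the closed current
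\[ \overline\beta=-f_*(\chi^2)-dd^cu=dd^c(\varphi-u)-\Theta-f_*(\chi^2) \]
on $Y$. Being direct images of smooth forms, $\Theta$ and $f_*(\chi^2)$ put no mass on $Y\setminus Y^\circ$. Hence $\overline\beta$ is a positive extension of $\beta$, in the class $-f_*(h'^2)$. Since $g$ has bounded potentials, $\overline\beta\wedge g^{p-1}$ is a positive measure of mass $-h^{p-1}h'^2$. By \eqref{eq:I1},
\begin{equation}\label{eq:b}
\int_{Y^\circ}|b|^2d\mu\leq I.
\end{equation}

\emph{Step 4: equality.} By \eqref{eq:xi}, \eqref{eq:xib} and \eqref{eq:b}, we have $\int|\xi-b|^2d\mu\leq I-2I+I=0$. Thus $b_j=\xi_j$ for all $j$. Integrate the closed form $\widetilde\chi$ over a smooth family of cycles in the class $\gamma$. Up to sign, the result is the $1$-form
\[ i\sum_j\Big(\Big(\int_\gamma\xi_j\Big)d\bar z_j-\Big(\int_\gamma\bar\xi_j\Big)dz_j\Big)=\iota_{v_\gamma+\bar v_\gamma}\,g, \]
which is therefore closed. So $v_\gamma+\bar v_\gamma$ preserves the K\"ahler form. It also preserves the complex structure, and hence the metric.
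\end{proof}

\section{From Killing fields to abelian varieties}

The fields $v_\gamma$ are multivalued. We first show that their monodromy is finite.

\begin{lemma}\label{lem:VHS}
Let $Y^\bullet$ be a smooth big open subset of a projective variety $Y^c$ with canonical singularities and $K_{Y^c}\sim0$. Then every polarized integral variation of Hodge structure of weight one on $Y^\bullet$ has finite monodromy.
\end{lemma}
\begin{proof}
Let $\theta\colon T_{Y^\bullet}\to\Hom(E^{1,0},E^{0,1})$ be the derivative of the period map. By Griffiths's formula \cite{Griffiths}, the curvature of the target in the direction $v$, evaluated on a vector $\phi$, is $-|\theta_v^*\phi|^2-|\phi\,\theta_v^*|^2$.

Let $\Gamma\subseteq Y^\bullet$ be a general complete intersection curve of large degree in $Y^c$. Since $Y^c$ is not uniruled, $\Omega^1_{Y^\bullet}|_\Gamma$ is nef by Miyaoka's theorem \cite[Corollary~8.6]{Miyaoka}. It has degree zero, so its dual is nef too. Hence the saturation of $\theta(T_{Y^\bullet}|_\Gamma)$ has non-negative degree. As curvature decreases in subbundles, the above expression vanishes for all $v$ tangent to $\Gamma$ and all $\phi$ in this subbundle. Taking $\phi=\theta_v$ gives $\theta_v=0$. Such $v$ are dense in the tangent bundle, so $\theta=0$. The monodromy then preserves both the Hodge metric and a lattice.
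\end{proof}

Let $\widehat Y\to Y^c$ be a quasi-\'etale Galois cover with group $G$, and let $\widehat Y^\bullet$ be the preimage of $Y^\bullet$. Then $\widehat Y$ is canonical with trivial canonical class. It is not uniruled, so $\Aut^0(\widehat Y)$ is an abelian variety. Its Lie algebra is $\mathfrak a=\HH^0(\widehat Y^\bullet,T_{\widehat Y})$. By the theorem of Nishi--Matsumura \cite{Matsumura}, the map $\Aut^0(\widehat Y)\to\Alb(\widehat Y)$ has finite kernel. We can therefore choose a $G$-stable space $W$ of holomorphic $1$-forms, pulled back from $\Alb(\widehat Y)$, which is dual to $\mathfrak a$. Let $\Omega^\perp$ be the annihilator of $\mathfrak a$. On $\widehat Y^\bullet$ we have
\begin{equation}\label{eq:splitting}
\Omega^1=(W\otimes\cO)\oplus\Omega^\perp,\qquad\Hom(\Omega^\perp,\cO)=0.
\end{equation}
Indeed, a linear form on $\Omega^\perp$ extends by the splitting to a global vector field, and such a field annihilates $\Omega^\perp$.

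\begin{setup}\label{setup}
Let $(f_s)$ be a system of fibrations of Calabi--Yau type on $V$ with $p,q\geq1$, and let $(\omega_s,h_s)$ be associated pairs as above. Let $T$ be a smooth affine dense open subset, not containing zero, of the generic closure of the $\omega_s$ in $\HH^0(V,\Omega^p_V)$. Let $\boldsymbol\Omega$ be the pullback of $\Omega^1_V$ to $V\times T$. Let $\cN\subseteq\boldsymbol\Omega$ be the saturated subsheaf of rank $p$ defined by the universal $p$-form. A vector field $\partial$ on $T$ acts on $\boldsymbol\Omega$ and induces a linear map
\[ \delta^0_\partial\colon\cN\to\boldsymbol\Omega/\cN . \]
A subscript $s$ denotes restriction to $V\times\{\omega_s\}$. We omit it from the maps when $s$ is fixed.
\end{setup}

\begin{proposition}\label{prop:first}
In Setup~\ref{setup}, the following holds for almost all $s$. There is a quasi-\'etale Galois cover $\widehat Y\to Y_s^c$, with $G$, $W$ and $\Omega^\perp$ as above, such that on a smooth projective model $\widehat V$ of $\CC(V)\cdot\CC(\widehat Y)$ we have, for every $\partial$,
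\[ \delta^0_\partial(\Omega^\perp)=0\qquad\text{and}\qquad\delta^0_\partial(w)=\varphi_\partial(w)\bmod N_s\quad(w\in W), \]
where $\varphi_\partial\colon W\to\HH^0(\widehat V,\Omega^1_{\widehat V})$ is a $G$-equivariant linear map.
\end{proposition}
\begin{proof}
View the $(\omega_s,h_s)$ as points of a real vector space, and let $\mathcal W$ be their generic closure in its complexification. Then $\mathcal W$ is defined over $\RR$ and its real points satisfy \eqref{eq:relations}. The $\CC$-linear extension of the first projection maps $\mathcal W$ dominantly to the closure of $T$. By generic smoothness, almost all $(\omega_s,h_s)$ are smooth points of $\mathcal W$ at which this map is submersive. Near such a point $\mathcal W(\RR)$ is a manifold whose tangent space spans that of $\mathcal W$. Thus $f=f_s$ has finitely many variations whose vectors $\omega'$ span the tangent space of $T$ over $\CC$. It suffices to treat the corresponding maps $\xi$.

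On a real-analytic Riemannian manifold, the germs of Killing fields form a local system \cite{Nomizu}. This applies to $(Y^\bullet,g)$. Let $\Pi$ be the kernel of the surjection $\pi_1(Y^\circ)\to\pi_1(Y^\bullet)$. By Proposition~\ref{prop:killing}, we have $v_{\tau\gamma}=v_\gamma$ for all $\tau\in\Pi$. Regard $\xi$ as a section of $T_{Y^\circ}\otimes R^1f_*\CC$. It is then a section of $T_{Y^\circ}\otimes\VV$, where $\VV=(R^1f_*\QQ)^\Pi$.

The local system $\VV$ is a sum of isotypic components of $R^1f_*\QQ$, so it is a sub-variation of Hodge structure \cite[\S4.2]{Deligne}. It extends to $Y^\bullet$ as a local system, and hence as a variation of Hodge structure \cite[Theorem~9.5]{Griffiths}. By Lemma~\ref{lem:VHS}, it becomes trivial on a finite \'etale Galois cover of $Y^\bullet$. Let $\widehat Y$ be the normalization of $Y^c$ in this cover.

On $\widehat Y$ the $v_\gamma$ are single-valued. They extend to $\widehat Y^\bullet$, because their real parts are sections of the local system of Killing fields. So they lie in $\mathfrak a$, and $\xi=\sum_jv_j\otimes e_j$ with $v_j\in\mathfrak a$ and flat sections $e_j$ of $\VV$. This shows that $\xi$ kills $\Omega^\perp$, and that $\xi(w)$ is a flat section of type $(1,0)$ for $w\in W$. By the global invariant cycle theorem \cite[4.1.1]{Deligne}, it is the restriction to the fibers of a holomorphic $1$-form on $\widehat V$. Finally, $\CC(\widehat V)/\CC(V)$ is Galois with group $G$ because $f$ has connected fibers, and averaging makes the lift equivariant.
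\end{proof}

We will use the following remark twice. If a saturated subsheaf of $\boldsymbol\Omega$ is stable under all $\partial$, then its restriction to $V\times\{t\}$ is independent of the general point $t\in T$. Indeed, the entries of its reduced echelon basis, with respect to a rational frame of $\Omega^1_V$, are killed by all $\partial$.

\begin{proof}[Proof of Theorem~\ref{thm:CY}]
Suppose that there are infinitely many pairwise inequivalent such fibrations, and choose a non-principal ultrafilter on them. Then $p,q\geq1$, and we are in Setup~\ref{setup} with $Y^c_s=Y_s$. In Proposition~\ref{prop:first} we have $W=0$ by assumption. So the maps $\delta^0_\partial$ vanish on $V\times\{\omega_s\}$ for almost all $s$, and hence vanish identically. By the remark, almost all $N_s$ coincide. Then almost all $k_s$ coincide, a contradiction.
\end{proof}

\section{The structure of connecting systems}

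Proposition~\ref{prop:first} describes a system only to first order, and on a cover which depends on $s$. We now remove both restrictions.

\begin{theorem}\label{thm:connecting}
Let $(f_s)$ be a connecting system on $V$. Suppose that almost all $s$ have the following property.
\begin{itemize}
\item[$(*)$] Some open subset of $Y_s$ is a big open subset of a projective variety $Y_s^{\min}$ with a klt boundary $\Delta_s$ with standard coefficients such that $K_{Y_s^{\min}}+\Delta_s\sim_\QQ0$. For some $r_s\geq1$, a generator $\sigma_s$ of $r_s(K_{Y_s^{\min}}+\Delta_s)$ pulls back to a regular section of $L_s^{\otimes r_s}$.
\end{itemize}
Then there is a finite extension $K'/\CC(V)$ such that, for every finite extension $K''/K'$, the algebraic closure of $k_s$ in $K''$ is the function field of an abelian variety for almost all $s$.
\end{theorem}
\begin{proof}
\emph{Step 1: reduction to fibrations of Calabi--Yau type.} By Lemma~\ref{lem:negligible}(iv) and (ii), the divisors $\frac1{r_s}\operatorname{div}(\sigma_s)$ on $V$ coincide for almost all $s$. So these $L_s$ differ by torsion line bundles. By Raynaud's theorem \cite{Raynaud}, an irreducible subvariety of an abelian variety with dense torsion points is a translate of an abelian subvariety. Hence the generic closure of the $L_s$ in $\Pic(V)$ is a translate of an abelian variety $P$.

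We show that $P=0$, using the derivative argument of Green--Lazarsfeld \cite{GL}. Let $\eta$ be a holomorphic $1$-form such that $\bar\eta\in\HH^1(V,\cO_V)$ is tangent to $P$. For almost all $s$, generic base change shows that the inclusion $\iota\in\HH^0(\Omega^p_V\otimes L_s^{-1})$ deforms with $L_s$ along $P$. Therefore $\iota\cup\bar\eta=0$.

Let $\pi\colon V'\to V$ be a smooth model of the cover obtained by extracting an $r_s$-th root $\omega$ of $\sigma_s$. Then $\omega$ is a regular section of $\pi^*L_s$, and multiplying by it gives $\omega\wedge\pi^*\bar\eta=0$ in $\HH^{p,1}(V')$. It follows that the holomorphic form $\omega\wedge\pi^*\eta$ has $L^2$-norm zero. Thus $\eta$ is a section of $N_s$ for almost all $s$, and $\eta=0$ by Lemma~\ref{lem:negligible}(iii).

So almost all $L_s$ are isomorphic. As the divisors $\frac1{r_s}\operatorname{div}(\sigma_s)$ also agree, the field $\CC(V')$ is the same for almost all $s$. The algebraic closure of $k_s$ in it is the function field of the cover $Y_s^c\to Y_s^{\min}$ obtained by extracting the root of $\sigma_s$. This cover has ramification index $m$ over a component of $\Delta_s$ with coefficient $1-\frac1m$, and it is unramified over all other divisors. Hence $Y_s^c$ is klt and $\omega$ generates its canonical sheaf, so $Y_s^c$ is canonical. After replacing $V$ by $V'$ and $f_s$ by the Stein factorization of $f_s\circ\pi$, we are in Setup~\ref{setup}.
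\smallbreak

\emph{Step 2: the derived flag.} Let $\cF\subseteq\boldsymbol\Omega^\vee$ be the annihilator of $\cN$. It is involutive, because holomorphic forms on $V$ are closed. The Lie derivative along $\cF$ defines the flat partial connection $\nabla$ of Bott on $\cN$. Over $Y_s^\circ$, the horizontal sections of $N_s$ are locally the pullbacks of $1$-forms on $Y_s$.

We define $\nabla$-stable saturated subsheaves $\cN=\cK^0\supseteq\cK^1\supseteq\cdots$ as follows. Let $\delta^i_\partial\colon\cK^i\to\boldsymbol\Omega/\cK^i$ be the linear map induced by $\partial$. Let $\cK^{i+1}$ be the largest $\nabla$-stable subsheaf of $\cK^i$ killed by all $\delta^i_\partial$. For $i\geq1$, the map $\delta^i_\partial$ takes values in $\cK^{i-1}/\cK^i$. The sequence stabilizes at a subsheaf $\cK^\infty$ which is stable under all $\partial$. By generic flatness we may shrink $T$ so that all $\cK^i$ restrict to saturated subsheaves of $\Omega^1_V$.

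At the generic point, the annihilator of $\cK^{i+1}$ in $(\cK^i)^\vee$ is spanned by the linear forms
\[ \lambda=\nabla_{u_1}\cdots\nabla_{u_k}(\ell\circ\delta^i_\partial),\qquad k\geq0,\quad u_j\in\cF,\quad\ell\in(\boldsymbol\Omega/\cK^i)^\vee . \]
Choose a dense affine open $U\subseteq V\times T$ on which the universal $p$-form has no zeros, all $\cK^i$ are subbundles, and $(\cK^i/\cK^{i+1})^\vee$ is generated by such forms with $u_j$ and $\ell$ regular. A horizontal section $\eta$ of $\cK^i_s$ satisfies
\begin{equation}\label{eq:lambda}
\lambda(\eta)=u_1\cdots u_k\,\big(\ell(\delta^i_\partial\eta)\big).
\end{equation}
So $\cK^{i+1}_s$ is locally generated on $U_s$ by those horizontal sections of $\cK^i_s$ which are killed by all $\delta^i_\partial$.

Let $s$ be as in Proposition~\ref{prop:first}, with $U_s\neq\emptyset$. We claim that there are $G$-stable subspaces $W=W^0\supseteq W^1\supseteq\cdots$ with the following two properties.
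\begin{itemize}
\item[(a)] At the generic point of $\widehat V$, the sheaf $\cK^i_s$ is spanned by $W^i$ and $\Omega^\perp$.
\item[(b)] For $i\geq1$, the map $\delta^i_\partial$ kills $\Omega^\perp$ and is given on $W^i$ by a $G$-equivariant $\CC$-linear map $W^i\to W^{i-1}/W^i$.
\end{itemize}
Let $W^1$ be the space of $w$ such that all $\varphi_\partial(w)$ vanish on one smooth fiber, or equivalently on every smooth fiber. Then (a) holds for $i=1$ by Proposition~\ref{prop:first}. Moreover, (a) and (b) for $i$ imply (a) for $i+1$, with $W^{i+1}$ the common kernel of the maps in (b). It remains to prove (b), assuming (a) up to $i$.

Write $\delta^i_\partial$ as a matrix with respect to frames pulled back from $\widehat Y$. Its entries are regular along the general fiber, so they are rational functions on $\widehat Y$. We obtain a rational homomorphism
\begin{equation}\label{eq:hom}
(W^i\otimes\cO)\oplus\Omega^\perp\ratmap(W^{i-1}/W^i)\otimes\cO
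\end{equation}
on $\widehat Y^\bullet$. Let $D\subseteq Y_s^\bullet$ be a prime divisor, and choose a prime divisor of $V$ dominating it. At a general point of the latter, $f_s$ has the form $(x^a,z_2,\dots,z_p)$ and $N_s=\langle dx,dz_2,\dots,dz_p\rangle$. Thus $x^{a-1}N_s\subseteq f_s^*\Omega^1_{Y_s}\subseteq N_s$. Since $\delta^i_\partial\colon\cK^i_s\to N_s/\cK^i_s$ is regular and $\widehat Y^\bullet\to Y_s^\bullet$ is \'etale, the pole order of \eqref{eq:hom} over $D$ is at most $(a-1)/a<1$. Hence \eqref{eq:hom} is regular on $\widehat Y^\bullet$. Regular functions on $\widehat Y^\bullet$ are constant, so (b) follows from \eqref{eq:splitting}.
\smallbreak

\emph{Step 3: $\widehat Y$ is an abelian variety.} The sheaf $\cK^\infty_s$ is the same for almost all $s$. Fix such an $s$. Then $\Omega^\perp$ and $W^\infty$ lie in the pullback of $N_{s'}$ to $\widehat V$ for almost all $s'$. We may assume that $\widehat V\to V$ is a morphism, and the induced system on $\widehat V$ is connecting. Lemma~\ref{lem:negligible}(iii) gives $W^\infty=0$.

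A rational function on $\widehat Y$ which is invariant under $\Aut^0(\widehat Y)$ has its differential in $\Omega^\perp$. It is therefore algebraic over almost all $k_{s'}$, and so it is constant. By Rosenlicht's theorem, the abelian variety $\Aut^0(\widehat Y)$ has a dense orbit. Thus $\widehat Y$ is an abelian variety, $W=\HH^0(\widehat Y,\Omega^1)$, and $\omega_s$ spans $\bigwedge^pW$.
\smallbreak

\emph{Step 4: the cover is independent of $s$.} Let $K_s\subseteq\CC(\widehat V)$ be the fixed field of the kernel of $G\to\GL(W)$. It is Galois over $\CC(V)$. Its degree is bounded independently of $s$, because the image of $G$ is a finite subgroup of $\GL_{2p}(\ZZ)$. Let $E\subseteq V$ be a prime divisor over which $K_s$ ramifies. Then $E$ does not dominate $Y_s$. We claim that $E$ does not meet $U_s$.

Suppose that it does. Let $\widehat E$ be a divisor over $E$ on the normalization of $V$ in $\CC(\widehat V)$, and work near a general point of $\widehat E$. A generator $\tau$ of the inertia group fixes $\widehat E$ pointwise and acts nontrivially on $W$. Since $E$ does not dominate $Y_s$, the sections of $\cF_s$ are tangent to $E$. They therefore lift to regular vector fields tangent to $\widehat E$.

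Let $w\in W^i$ be an eigenvector of $\tau$. We show by induction on $i$ that its class is a regular section of the pullback of $\cK^i_s/\cK^{i+1}_s$, and that this section vanishes along $\widehat E$ if the eigenvalue is not $1$. By \eqref{eq:lambda}, it suffices to prove the same for the functions $\ell(\delta^i_\partial w)$. For $i=0$, the form $\ell$ is a section of $\cF_s$, and the function is its pairing with $\varphi_\partial(w)$. The latter is a holomorphic $1$-form with the same eigenvalue as $w$, so it pulls back to zero on $\widehat E$ if this eigenvalue is not $1$. For $i\geq1$, property (b) shows that $\delta^i_\partial w$ is the class of an element of $W^{i-1}$ in the same eigenspace, and the induction hypothesis applies.

Since $W^\infty=0$, there is an eigenbasis of $W$ adapted to the quotients $W^i/W^{i+1}$. Its wedge product is a section of the pullback of $\det N_s$ which vanishes along $\widehat E$. But this product is a nonzero multiple of $\omega_s$, which generates $\det N_s$ on $U_s$. This contradiction proves the claim.

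The divisorial components of $V\setminus U_s$ have bounded degree. So the set of numerical classes of the branch components of $K_s$ is the same for almost all $s$. These classes have degree zero on $\alpha_s$, so they are negligible. By Lemma~\ref{lem:negligible}(ii), the branch divisor itself is the same for almost all $s$. Its complement has only finitely many \'etale covers of bounded degree. Hence almost all $K_s$ are equal to a single field $K'$.
\smallbreak

\emph{Step 5: conclusion.} Let $V''\to V$ be a smooth projective model of $K''$, with its induced connecting system $f''_s\colon V''\to Y''_s$. For almost all $s$, the forms in $W$ give holomorphic $1$-forms on $V''$ which generically span the conormal sheaf of $f''_s$. They descend to a resolution of $Y''_s$, which thus has maximal Albanese dimension. Moreover $L_{f''_s}$ is effective. By Lemma~\ref{lem:negligible}(iv) and (i), the plurigenera of this resolution are bounded, so its Kodaira dimension is zero. By Kawamata's theorem \cite[Theorem~1]{Kawamata}, its Albanese map is then surjective with connected fibers. Being generically finite, it is birational.
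\end{proof}

\section{The proof of the main theorems}\label{sec:proofs}

The assumptions on the singularities in Definition~\ref{def:psef} enter through the following lemma.

\begin{lemma}\label{lem:boundary}
Let $f\colon X\to Y$ be a pseudo-effective fibration and let $\mu\colon\widetilde Y\to Y$ be a projective log resolution of $(Y,\Delta|_Y)$. There is a $\QQ$-divisor $\widetilde\Delta$ with snc support and coefficients in $[0,1)$ which has the following properties.
\begin{enumerate}
\item We have $K_{\widetilde Y}+\widetilde\Delta=\mu^*(K_Y+\Delta)+F$, where $F$ is effective and its components are exactly the $\mu$-exceptional divisors.
\item Let $\widetilde X\to X$ be a smooth proper modification which maps to $\widetilde Y$. For divisible $r$, local sections of $r(K_{\widetilde Y}+\widetilde\Delta)$ pull back to regular sections of $(\Omega^{\dim Y}_{\widetilde X})^{\otimes r}$.
\end{enumerate}
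\end{lemma}
\begin{proof}
In the terminal case, take $\widetilde\Delta=0$. In the other case, write $\mu^*(K_Y+\Delta)=K_{\widetilde Y}+\sum c_iD_i$, where the sum includes all exceptional divisors. Since $f$ is surjective, $Y$ does not meet $\lfloor\Delta\rfloor$, so all $c_i<1$. Put $\varepsilon=\frac12\min(1-c_i)$. Give $D_i$ the coefficient $\max(c_i+\varepsilon,0)$ in $\widetilde\Delta$ if it is exceptional, and $c_i$ otherwise. Then (i) holds.

Let $E\subseteq\widetilde X$ be a prime divisor not dominating $Y$, with valuation $v$. For an $r$-canonical form $\sigma$ on the base, let $r\,a(\sigma)$ be the order along $E$ of its pullback as a section of $\Omega^{\dim Y}(\log E)^{\otimes r}$. The pullback is regular along $E$ if $a(\sigma)\geq1$. On a smooth model of the base, let $y_j$ be regular parameters at the generic point of the center of $v$. If $\sigma$ generates $r(K+\sum d_j\operatorname{div}y_j)$ there, then writing it in terms of the $dy_j/y_j$ gives
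\begin{equation}\label{eq:logorder}
a(\sigma)\geq\sum_j(1-d_j)\,v(y_j).
\end{equation}

Let $\sigma_0$ and $\sigma$ be local generators of $r(K_Y+\Delta)$ and $r(K_{\widetilde Y}+\widetilde\Delta)$. On $Y$, each term of \eqref{eq:logorder} for $\sigma_0$ is at least $1$, because $f$ is a morphism to the C-pair. This settles the case where the center of $v$ on $Y$ is a divisor. Otherwise $a(\sigma_0)\geq2$. If the center on $\widetilde Y$ lies on an exceptional divisor with coefficient zero, then \eqref{eq:logorder} gives $a(\sigma)\geq1$. If not, then
\[ a(\sigma)=a(\sigma_0)-\varepsilon\sum_{D_i\text{ exceptional}}v(D_i)\geq\tfrac12a(\sigma_0)\geq1, \]
by \eqref{eq:logorder} for $\sigma_0$ on $\widetilde Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
By Chow's lemma and resolution, we may assume that $X$ is quasi-projective. Suppose that the pseudo-effective fibrations $f_s$ do not lie in finitely many abelian families. Then some ultrafilter on them contains the complement of every abelian family. We will show that almost all $f_s$ lie in one abelian family, which is a contradiction.

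Put $K=\CC(X)$. Choose a member $S'$ of the ultrafilter for which $\bigcap_{s\in S'}k_s$ has maximal transcendence degree. This field is algebraically closed in $K$, so it does not change when $S'$ shrinks within the ultrafilter. Let $\rho\colon X\ratmap B$ be the corresponding map of Lemma~\ref{lem:quotient}, with $B$ projective. If $k_s=\CC(B)$ for almost all $s$, we are done by taking $A'=A$ in Definition~\ref{def:family}. Assume that this is not the case.

Let $\Bbbk\subseteq\overline K$ be the algebraic closure of $\CC(B)$. It is isomorphic to $\CC$ as a field, so the results of the previous sections apply over it. Let $V$ be the geometric generic fiber of a resolution of $\rho$. By Lemma~\ref{lem:quotient}, it is a smooth \emph{projective} variety over $\Bbbk$. The Stein factorization of $V\to Y_s\otimes\Bbbk$ is a fibration $V\to Y_{s,\Bbbk}$ with function field $k_s\Bbbk$. These fibrations form a connecting system. Indeed, if a function is algebraic over almost all $k_s$, then its minimal polynomial over $K$ has coefficients in $\CC(B)$. From now on, $L_s$ refers to this system.

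We verify $(*)$. Choose $\mu\colon\widetilde Y\to Y_s$ as in Lemma~\ref{lem:boundary} such that $\widetilde Y\to B$ is a morphism. Let $\widetilde Y_\Bbbk$ be the geometric generic fiber. It is smooth and projective, being the image of a modification of $V$. The birational morphism $\widetilde Y_\Bbbk\to Y_{s,\Bbbk}$ is an open immersion on the locus where $\mu$ is an isomorphism. We have
\[ K_{\widetilde Y_\Bbbk}+\widetilde\Delta_\Bbbk=M+F_\Bbbk, \]
where $M$ is the pullback of $K_{\overline Y}+\Delta$ and is thus pseudo-effective.

By Lemma~\ref{lem:boundary}(ii), local sections of $r(K_{\widetilde Y_\Bbbk}+\widetilde\Delta_\Bbbk)$ pull back to regular pluriforms on a modification of $V$. Pushing forward to $V$, we see that $L_s$ is pseudo-effective. We also see that, for each divisor $D$ on $\widetilde Y_\Bbbk$, there is a divisor $D'$ on $V$ such that
\[ h^0\big(m(K_{\widetilde Y_\Bbbk}+\widetilde\Delta_\Bbbk)+D\big)\leq h^0(V,mL_s+D') \]
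for all divisible $m$. For almost all $s$, the right-hand side is bounded by Lemma~\ref{lem:negligible}(iv) and (i). Theorem~\ref{thm:MMP} then gives a birational contraction $\phi\colon\widetilde Y_\Bbbk\ratmap Y^{\min}$ with $\phi_*M+\phi_*F_\Bbbk\sim_\QQ0$. Since $\phi_*M$ is pseudo-effective, $\phi_*F_\Bbbk=0$. In other words, $\phi$ contracts all $\mu$-exceptional divisors. Hence $\phi_*\widetilde\Delta_\Bbbk$ has standard coefficients, and a big open subset of $Y^{\min}$ is an open subset of $Y_{s,\Bbbk}$. The minimal model program preserves pluricanonical sections, so a generator on $Y^{\min}$ is a section of $r(K_{\widetilde Y_\Bbbk}+\widetilde\Delta_\Bbbk)$ and pulls back to a regular section of $L_s^{\otimes r}$. This proves $(*)$.

Let $K'/K\Bbbk$ be the extension given by Theorem~\ref{thm:connecting}. Choose a finite Galois extension $K_1/K$ with $K'\subseteq K_1\Bbbk$, and let $G$, $F_1$, $Z$ and $A$ be as in Definition~\ref{def:family}. Let $\ell_s$ be the algebraic closure of $k_s$ in $K_1$. Then $\ell_s\Bbbk$ is the algebraic closure of $k_s\Bbbk$ in $K_1\Bbbk$, so it is the function field of an abelian variety for almost all $s$. Consequently $\ell_s$ is the function field of its own Albanese torsor $Z_s$ over $F_1$.

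The induced map $Z\to Z_s$ is surjective. Let $A_s\subseteq A$ be the identity component of the kernel of its linear part. Then $Z/A_s\to Z_s$ is finite and $\Spec K_1\to Z/A_s$ is dominant. As $\ell_s$ is algebraically closed in $K_1$, we get $Z_s=Z/A_s$. Finally $\ell_s$ is $G$-stable, so $A_s$ is $G$-stable and
\[ k_s=\ell_s^G=F_1(Z/A_s)^G. \qedhere \]
\end{proof}

The last step is an equivariant version, for torsors, of the theorem of Lenstra--Oort--Zarhin.

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
By Theorem~\ref{thm:structure}, it suffices to treat one abelian family. We show that the varieties $Z/A'$ are finite in number up to $G$-equivariant isomorphism.

Let $R=\End_{F_1}(A)^G$. The algebra $R_\QQ$ is semisimple, since the trace form of $\End_{F_1}(A)_\QQ$ stays nondegenerate on the invariants. A $G$-stable abelian subvariety $A'$ is the image of a $G$-invariant rational projector, obtained by averaging. It is therefore determined by the right ideal of those elements of $R_\QQ$ whose image lies in $A'$. The right ideals form finitely many orbits under left multiplication by $R_\QQ^\times$, and their stabilizers are parabolic. By Borel's theorem \cite[Proposition~15.6]{Borel}, an arithmetic subgroup of a connected reductive $\QQ$-group $\mathbf G$ has finitely many orbits on $\mathbf G(\QQ)/\mathbf P(\QQ)$ for every parabolic $\QQ$-subgroup $\mathbf P$. Thus, for each $m\geq1$, the group $\Gamma_m=R^\times\cap(1+mR)$ has finitely many orbits on the $G$-stable abelian subvarieties.

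Choose a $G$-invariant zero-cycle $\zeta$ on $Z$ of some degree $m\geq1$. It defines an equivariant morphism $\nu\colon Z\to A$, $z\mapsto m[z]-\zeta$, with $\nu(z+a)=\nu(z)+ma$. For $u=1+m\varphi\in\Gamma_m$, the map $z\mapsto z+\varphi(\nu(z))$ is an equivariant automorphism of $Z$ with linear part $u$. It induces an equivariant isomorphism $Z/A'\cong Z/u(A')$.
\end{proof}

\section{Rational maps}\label{sec:rational}

One would like to allow all dominant rational maps with irreducible general fibers onto non-uniruled varieties. Our results cover any collection of such maps which become pseudo-effective fibrations on a common open subset of a common model of $X$. For instance, they cover all such maps onto smooth projective varieties without rational curves, since these extend to morphisms on any smooth compactification of $X$.

In general, a rational map still provides a pair $(\omega,h)$ with $h\omega=0$, but its indeterminacy contributes to $h^{p+1}$, and \eqref{eq:I1} is lost. This is a real difference: the maps \eqref{eq:K3} show that Theorem~\ref{thm:CY} is false for rational maps. They do form an abelian family, however. We expect Theorems~\ref{thm:finite} and~\ref{thm:structure} to hold for rational maps, and we leave this open.

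\begin{thebibliography}{BDPP13}

\bibitem[BJR26]{BJR} F.~Bartsch, A.~Javanpeykar, and E.~Rousseau. The theorem of Maehara--Severi for maps of general type. arXiv:2602.02314.

\bibitem[Bor69]{Borel} A.~Borel. \emph{Introduction aux groupes arithm\'etiques}. Hermann, 1969.

\bibitem[BDPP13]{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u aun, and T.~Peternell. The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension. \emph{J. Algebraic Geom.} 22 (2013).

\bibitem[Cam81]{Campana81} F.~Campana. Cor\'eduction alg\'ebrique d'un espace analytique faiblement k\"ahl\'erien compact. \emph{Invent. Math.} 63 (1981).

\bibitem[Del71]{Deligne} P.~Deligne. Th\'eorie de Hodge, II. \emph{Publ. Math. IH\'ES} 40 (1971).

\bibitem[Det95]{Dethloff} G.~Dethloff. Iitaka--Severi's conjecture for complex threefolds. arXiv:alg-geom/9505016.

\bibitem[Dru11]{Druel} S.~Druel. Quelques remarques sur la d\'ecomposition de Zariski divisorielle sur les vari\'et\'es dont la premi\`ere classe de Chern est nulle. \emph{Math. Z.} 267 (2011).

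\bibitem[EGZ09]{EGZ} P.~Eyssidieux, V.~Guedj, and A.~Zeriahi. Singular K\"ahler--Einstein metrics. \emph{J. Amer. Math. Soc.} 22 (2009).

\bibitem[Gon11]{Gongyo} Y.~Gongyo. On the minimal model theory for dlt pairs of numerical log Kodaira dimension zero. \emph{Math. Res. Lett.} 18 (2011).

\bibitem[GL87]{GL} M.~Green and R.~Lazarsfeld. Deformation theory, generic vanishing theorems, and some conjectures of Enriques, Catanese and Beauville. \emph{Invent. Math.} 90 (1987).

\bibitem[Gri70]{Griffiths} P.~Griffiths. Periods of integrals on algebraic manifolds, III. \emph{Publ. Math. IH\'ES} 38 (1970).

\bibitem[Gui02]{Guillot} A.~Guillot. Sur les exemples de Lins Neto de feuilletages alg\'ebriques. \emph{C. R. Math. Acad. Sci. Paris} 334 (2002).

\bibitem[HM06]{HM} C.~Hacon and J.~McKernan. Boundedness of pluricanonical maps of varieties of general type. \emph{Invent. Math.} 166 (2006).

\bibitem[HKP06]{HKP} J.-M.~Hwang, S.~Kebekus, and T.~Peternell. Holomorphic maps onto varieties of non-negative Kodaira dimension. \emph{J. Algebraic Geom.} 15 (2006).

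\bibitem[Kaw81]{Kawamata} Y.~Kawamata. Characterization of abelian varieties. \emph{Compositio Math.} 43 (1981).

\bibitem[KMM92]{KMM} J.~Koll\'ar, Y.~Miyaoka, and S.~Mori. Rational connectedness and boundedness of Fano manifolds. \emph{J. Differential Geom.} 36 (1992).

\bibitem[Leh14]{Lehmann} B.~Lehmann. Numerical triviality and pseudo-effective divisors. \emph{J. Reine Angew. Math.} 695 (2014).

\bibitem[LOZ96]{LOZ} H.~W.~Lenstra, Jr., F.~Oort, and Yu.~G.~Zarhin. Abelian subvarieties. \emph{J. Algebra} 180 (1996).

\bibitem[LN02]{LinsNeto} A.~Lins Neto. Some examples for the Poincar\'e and Painlev\'e problems. \emph{Ann. Sci. \'Ecole Norm. Sup.} 35 (2002).

\bibitem[Mae83]{Maehara} K.~Maehara. A finiteness property of varieties of general type. \emph{Math. Ann.} 262 (1983).

\bibitem[Mat63]{Matsumura} H.~Matsumura. On algebraic groups of birational transformations. \emph{Atti Accad. Naz. Lincei Rend.} 34 (1963).

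\bibitem[Miy87]{Miyaoka} Y.~Miyaoka. Deformations of a morphism along a foliation and applications. In \emph{Algebraic geometry, Bowdoin 1985}, Proc. Sympos. Pure Math. 46, 1987.

\bibitem[Nak04]{Nakayama} N.~Nakayama. \emph{Zariski-decomposition and abundance}. MSJ Memoirs 14, 2004.

\bibitem[Nom60]{Nomizu} K.~Nomizu. On local and global existence of Killing vector fields. \emph{Ann. of Math.} 72 (1960).

\bibitem[Ray83]{Raynaud} M.~Raynaud. Sous-vari\'et\'es d'une vari\'et\'e ab\'elienne et points de torsion. In \emph{Arithmetic and geometry I}, Progr. Math. 35, 1983.

\bibitem[Tak06]{Takayama} S.~Takayama. Pluricanonical systems on algebraic varieties of general type. \emph{Invent. Math.} 165 (2006).

\bibitem[Tsu07]{Tsuji} H.~Tsuji. Pluricanonical systems of projective varieties of general type II. \emph{Osaka J. Math.} 44 (2007).

\end{thebibliography}

\end{document}
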